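\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\J}{\mathcal J}
\newcommand{\e}{\varepsilon}

\title[Chern--Simons vortices with prescribed flux]{Non-Abelian Chern--Simons vortices with prescribed flux in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the relativistic counterpart of the Toda system,
$$-\Delta u_i=\sum_jK_{ij}e^{u_j}-\sum_{j,k}K_{ij}K_{jk}e^{u_j+u_k}-4\pi\sum_l\delta_{p_{il}}\quad\hbox{in }\R^2,$$
where $K$ is the Cartan matrix of any simple Lie algebra. For every nonempty configuration of vortex points and every non-topological or mixed vacuum, we show that the fluxes of finite energy solutions have asymptotic density one. The proof is variational. It combines a lower bound under finitely many moment conditions with a Borsuk--Ulam argument, and it needs no blow-up analysis.
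\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be the Cartan matrix of a simple Lie algebra of rank $n$. For $i=1,\dots,n$ fix points $p_{i1},\dots,p_{iN_i}\in\R^2$, not necessarily distinct, and consider
\begin{equation}\label{cs0}
-\Delta u_i=\sum_jK_{ij}e^{u_j}-\sum_{j,k}K_{ij}K_{jk}e^{u_j+u_k}-4\pi\sum_{l=1}^{N_i}\delta_{p_{il}}\quad\hbox{in }\R^2 .
\end{equation}
These are the vortex equations of the relativistic self-dual Chern--Simons--Higgs theory, with the coupling constant scaled to one; see \cite{dunne,tar,ybook}. Without the double sum, \eqref{cs0} is the Toda system, and this link is one of the main reasons for studying the latter. For the Toda system there is now a developed existence theory, both by min-max methods \cite{mr,bjmr} and by degree counting \cite{llwyz}. Much less is known about \eqref{cs0}.

Write $K=AD$, with $A$ symmetric and $D$ a positive diagonal matrix. After adding constants to the $u_i$ and setting $t_i=e^{u_i}$, the system becomes
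\begin{equation}\label{cs}
-\Delta u=Af(u)-4\pi\mathcal P,\qquad f_i(u)=t_i\big(1-(At)_i\big),\qquad \mathcal P_i=\sum_l\delta_{p_{il}} .
\end{equation}
We only use that $A$ is symmetric, positive definite and irreducible, with $A_{ij}\le0$ for $i\ne j$. The energy of a solution is
$$\int_{\R^2}\Big(\sum_it_i|\nabla u_i|^2+Y(t)\Big),\qquad Y(t)=\sum_it_i\big(1-(At)_i\big)^2 .$$
The potential $Y$ has $2^n$ zeros, the \emph{vacua} $\tau^S$, $S\subset\{1,\dots,n\}$. They are defined by
$$\tau^S_i=0\quad(i\in S),\qquad (A\tau^S)_i=1\quad(i\notin S).$$
A solution with $t\to\tau^S$ at infinity is called \emph{topological} if $S=\emptyset$, \emph{non-topological} if $S=\{1,\dots,n\}$, and \emph{mixed} otherwise. For $S\neq\emptyset$ the fluxes are not quantized. They are determined by the decay rates $\beta_i>1$ in $u_i\sim-2\beta_i\log|x|$, $i\in S$, and the problem is to find which rates occur for given vortex points.

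Topological solutions exist for all vortex points \cite{y97,hly}. For $n=1$, non-topological solutions were found in \cite{sy,ci,cfl}, and \cite{ckl1} covers all fluxes above a threshold, with finitely many exceptions.

For $n=2$ the results are partial. Ao, Lin and Wei \cite{alw1,alw2} perturb entire solutions of the Toda system, under conditions on the vortex data, and obtain fluxes close to the Toda values. When all vortex points coincide, radial solutions with decay rates in an explicit region are found in \cite{ckl2,cl}. The loss of compactness that obstructs a degree theory for general vortex points is analysed in \cite{kll}. Mixed solutions in rank two are constructed by a perturbation argument in \cite{ckll}. We know of no published existence theorem with $S\ne\emptyset$ and general vortex points in rank $n\ge3$.

Our main result holds in every rank and for every such vacuum. We write $N=(N_1,\dots,N_n)$ and $\one=(1,\dots,1)$, and we extend vectors of $\R^S$ by zero.

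\begin{thm}\label{main}
Let the vortex points be arbitrary, with $N\ne0$, and let $S\neq\emptyset$. For every $\e>0$ there is $\beta_0$ with the following property. For almost every $\beta\in\R^S$ such that
$$|\beta|\ge\beta_0,\qquad \beta_i\ge\e|\beta|\quad(i\in S),$$
system \eqref{cs} has a solution for which, as $|x|\to\infty$,
$$u_i(x)+2\beta_i\log|x|\ \hbox{ has a finite limit }\ (i\in S),\qquad e^{u_i(x)}\to\tau_i^S\quad(i\notin S).$$
Its fluxes are $\int f_i(u)=4\pi\big(A^{-1}(N+\beta)\big)_i$ for $i\in S$, and its energy is $4\pi\,\one\cdot A^{-1}(N+\beta)$.
\end{thm}

In particular, the proportion of $\{\beta\in(1,\infty)^S:|\beta|\le R\}$ filled by decay rates of solutions tends to one as $R\to\infty$. The theorem does not decide what happens on the exceptional null set, for bounded $\beta$, or when $\min_i\beta_i=o(|\beta|)$.

The proof has the same parts as that of Malchiodi and Ruiz \cite{mr}: an improved lower bound for a non-coercive functional, test functions, a topological obstruction and a monotonicity argument. Their last ingredient, a compactness theorem for solutions, is not available here, and we do not use one. Three ideas are involved.

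First, for large flux one expects the plane to split into concentric rings, each occupied by a vacuum. For $n=1$ this picture appears in \cite{cfl,bg}, and the walls between the rings are the self-dual domain walls of \cite{kaolee}. We find the radii of the rings and show that they give a saddle of depth $c|\beta|^2$ among radial functions. The corresponding lower bound survives for non-radial functions if finitely many Fourier moments vanish. Moment conditions were used for singular Liouville equations in \cite{bm}.

Second, we truncate the functional so that it is rotation invariant up to an error $O(|\beta|^{3/2})$. If it had no critical points, spheres in its sublevels could be filled at almost no cost. Rotating the fillings repeatedly then produces an equivariant map that violates a Borsuk--Ulam theorem. The truncation and the filling step are inspired by the perturbation-from-symmetry method \cite{bb,rab}.

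Third, the functional is not monotone in $\beta$, but a weighted version of it is monotone at almost critical points. This follows from the Bogomol'nyi identity and an estimate of Modica--Mortola type \cite{modica}. It is enough for a version of Struwe's monotonicity trick \cite{struwe,jj,lucia}.

Section \ref{s2} fixes the notation and introduces the functional and its large flux limit. Section \ref{s3} contains the estimates on almost critical points and the improved inequality. The min-max argument is in Section \ref{s4}, and the topological lemma it needs is proved in the Appendix.

\section{Notations and preliminaries}\label{s2}

We fix $S\ne\emptyset$ and put $T=S^c$, $\tau=\tau^S$. For $z\in\R^n$ we write $z_J=(z_i)_{i\in J}$, $|z|_1=\sum|z_i|$ and $Q(z)=A^{-1}z\cdot z$. We also set $Q(\nabla v)=Q(\partial_1v)+Q(\partial_2v)$. The mean of $v$ on the circle $|x|=r$ is $\bar v(r)$, and a dot denotes $d/dr$.

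The large parameter is $b$. The vector $\xi$ ranges in a compact subset of $\mathcal C=\{\xi\in\R^S:\xi_i>0\}$, and $\beta=b\xi/2$. Positive constants $c,C$ do not depend on $b$, while $c_b,C_b$ may.

The entries of $A^{-1}$ are positive, and principal submatrices of $A$ have inverses with nonnegative entries. Hence $\tau^J_i>0$ for $i\notin J$. Let $\pi_J$ be the $Q$-orthogonal projection onto $\R^J$. It is characterized by $(\pi_Jz)_{J^c}=0$ and $(A^{-1}\pi_Jz)_J=(A^{-1}z)_J$. Explicitly, $(\pi_Jz)_J=z_J-A_{JJ^c}A_{J^cJ^c}^{-1}z_{J^c}$. Therefore
\begin{equation}\label{proj}
\one-A\tau^J=\pi_J\one,\qquad (\pi_Jz)_i\ge z_i\quad\hbox{if } i\in J\hbox{ and } z\ge0 .
\end{equation}
Let $W(t)=\frac12Q(\one-At)$, so that $f(u)=-\nabla_uW(e^u)$. Then
\begin{equation}\label{W}
W(t)-W(\tau^J)=\tfrac12Q\big(A(t-\tau^J)\big)-\pi_J\one\cdot t .
\end{equation}
So $W(\tau^J)=\frac12Q(\pi_J\one)$ is the minimum of $W$ on $\{t_J=0\}$, and it is strictly increasing in $J$.

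\subsection*{The functional}
Fix $\Lambda_0>\max_J|\tau^J|_1$ such that $At\cdot t\ge|t|_1$ whenever $|t|_1\ge\Lambda_0$. Fix $w_0>\max\{W(t):|t|_1\le\Lambda_0\}$. Let $\chi$ be smooth and nondecreasing, with $\chi(s)=s$ for $s\le w_0$, and constant for large $s$. Put
$$V(u)=\chi(W(e^u)),\qquad V_\infty=W(\tau),\qquad \omega=\min\{1,\ |t_S|_1+|t_T-\tau_T|^2\}.$$
The function $V$ is constant for $|t|_1\ge\Lambda_1$, for some $\Lambda_1>\Lambda_0$. Its derivatives are bounded, and those involving $u_i$ are $O(t_i)$. Using \eqref{W} we get
\begin{equation}\label{V}
\begin{gathered}
|V-V_\infty|+|\nabla V|^2+|(\nabla V)_S|\le C\omega,\qquad |\partial_iV|\,(1+|u_i|)\le C,\\
V-V_\infty\ge-C\min\{1,|t_S|_1\}.
\end{gathered}
\end{equation}
Choose $\e_0>0$ so small that for $t\geq0$, $|t-\tau|\le2\e_0$, we have
\begin{equation}\label{near}
|t|_1<\Lambda_0,\qquad t_i<1,\ (At)_i<\tfrac12\ \ (i\in S),\qquad t_i\ge c\ \ (i\in T),\qquad Y(t)\ge c\,\omega .
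\end{equation}

Let $B_{R_0}$ be an open disc centered at $0$ that contains the vortex points. Choose $u^0$ such that $u^0_i-2\sum_l\log|x-p_{il}|$ is smooth and such that, outside $B_{R_0}$, $u^0_i=0$ for $i\in S$ and $u^0_i=\log\tau_i$ for $i\in T$. Let $\ell$ be smooth and radial, with $\ell(y)=0$ for $|y|\le\frac12$ and $\ell(y)=\log|y|$ for $|y|\ge1$. For $b\geq 2R_0$ set
$$u^{b,\xi}=u^0-b\,\xi\,\ell(x/b),\qquad g^0=A^{-1}(4\pi\mathcal P-\Delta u^0),\qquad g^1=b^{-1}(\Delta\ell)(x/b)\,A^{-1}\xi .$$
Both $g^0$ and $g^1$ are smooth with compact support, and
$$m^0:=\int g^0=4\pi A^{-1}N,\qquad m^1:=\int g^1=4\pi A^{-1}\beta .$$
All entries of $m^0$ are positive, because $N\ne0$. Split $g^0=g^{\rm rad}+g^\perp$, where $g^{\rm rad}$ is the angular average, and let $L(v)=\int g^\perp\cdot v$.

We work in the Hilbert space
$$E=\{v\in H^1_{loc}(\R^2;\R^n):\nabla v\in L^2,\ v_T\in L^2\},\qquad \|v\|^2=\|\nabla v\|_2^2+\|v_T\|_2^2+|\bar v_S(1)|^2 ,$$
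in which $C_c^\infty$ is dense. Take $h$ smooth and bounded, with $0\le h'\le1$ and $h(s)=s$ for $|s|\le1$. With $u=u^{b,\xi}+v$, define
$$I_{b,\xi}(v)=\int_{\R^2}\Big(\frac12Q(\nabla v)+V(u)-V_\infty+(g^{\rm rad}+g^1)\cdot v\Big)+b^{3/2}h\big(b^{-3/2}L(v)\big).$$

We recall Trudinger's inequality. On an annulus $\mathcal A=\{s<|x|<es\}$, if $\int_{\mathcal A}|\nabla w|^2\le1$ and $\int_{\mathcal A}w=0$, then $\int_{\mathcal A}e^{cw^2}\le Cs^2$. Moreover,
\begin{equation}\label{mean}
|\bar w(r)|\le C\|w\|_*\sqrt{1+|\log r|},\qquad\hbox{where }\ \|w\|_*^2=\int Q(\nabla w)+|\bar w(1)|^2 .
\end{equation}
It follows that $\int_{|x|>1}|x|^{-2-s}e^{q|v|}$ is bounded on bounded subsets of $E$, for all $q,s>0$. Since $\beta_i>1$, we have $\omega\in L^1$, and $I_{b,\xi}(v)$ is of class $C^1$ in $(\xi,v)$. Its differential in $v$ is
$$I'(v)[\phi]=\int A^{-1}\nabla v\cdot\nabla\phi+(\nabla V(u)+g_v)\cdot\phi,\qquad g_v=g^{\rm rad}+g^1+h'\big(b^{-3/2}L(v)\big)g^\perp .$$
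Here $\|g_v\|_1\le Cb$ and $\|g_v\|_2+\|g_v\|_\infty\le C$. Testing with $\phi\in C_c^\infty$ shows that
\begin{equation}\label{weak}
\xi_k\to\xi,\quad v_k\rightharpoonup v,\quad I'_{b,\xi_k}(v_k)\to0\qquad\Longrightarrow\qquad I'_{b,\xi}(v)=0 .
\end{equation}
The circle group acts on $E$ by rotating $x$. Since $V$ and $h$ are bounded, and $u^{b,\xi}$ is radial outside $B_{R_0}$, every rotation $\mathcal R$ satisfies
\begin{equation}\label{rot}
|I_{b,\xi}(v\circ\mathcal R)-I_{b,\xi}(v)|\le Cb^{3/2}\qquad\hbox{for all }v\in E.
\end{equation}

\subsection*{The large flux limit}
The \emph{rescaling} of $v$ is $z(y)=v(by)/b$. Put $U=z-\xi\ell$, so that $u(by)=u^0(by)+bU(y)$, and
$$\mathcal D_\xi(z)=\int\frac12Q(\nabla z)+A^{-1}\xi\cdot z\,\Delta\ell .$$
By \eqref{mean}, as $b\to\infty$ and uniformly for bounded $\|z\|_*$,
\begin{equation}\label{scal}
b^{-2}I_{b,\xi}(v)=\mathcal D_\xi(z)+\int\big(V(u(by))-V_\infty\big)\,dy+o(1).
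\end{equation}
The limit functional is
$$\J(z)=\mathcal D_\xi(z)+\int\big(W(\tau^{J(y)})-W(\tau)\big)\,dy,\qquad J(y)=\{i:U_i(y)\ne0\}.$$

Given radii $R=(R_i)_{i\in S}$, put $R_i=\infty$ for $i\in T$ and $J_R(r)=\{i:R_i<r\}$. Define radial functions by
$$U^R(0)=0,\qquad r\dot U^R=-\pi_{J_R(r)}\xi,\qquad z^R=U^R+\xi\ell .$$
Then $z^R_T=0$, and $z^R$ is constant for large $r$. By \eqref{proj},
\begin{equation}\label{UR}
U_i^R=0\ \hbox{ for } r\le R_i,\qquad r\dot U^R_i\le-\xi_i\ \hbox{ for } r>R_i .
\end{equation}

We single out one choice of radii. Let $\Sigma(r)$ be the piecewise linear path with $\Sigma(0)=0$ and velocity $t^*(r)=\tau^{J^*(r)}$, where $J^*(r)$ is the set of those $i\in S$ for which $\Sigma_i$ has reached the value $(A^{-1}\xi)_i$. Each $\Sigma_i$, $i\in S$, increases at speed at least $c$ until a time $R_i^*\in(0,\infty)$, and is constant afterwards. For $r<R^*_i$ we have $(At^*)_i=1$ and $(A\Sigma)_i=r$. The characterization of $\pi_J$ therefore gives
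\begin{equation}\label{key}
\pi_{J^*(r)}\xi=A(\Sigma-rt^*),\qquad \pi_{J^*(r)}(\xi-r\one)=A\Sigma-r\one .
\end{equation}
Write $U^*$, $z^*$ for $U^{R^*}$, $z^{R^*}$, and $\J^*=\J(z^*)$. The first identity in \eqref{key} says that $A^{-1}\Delta U^*=\dot t^*$ in the sense of measures. Hence
\begin{equation}\label{expand}
\mathcal D_\xi(z^*+w)=\mathcal D_\xi(z^*)+\frac12\int Q(\nabla w)-2\pi\int_0^\infty r\,\bar w\cdot dt^* .
\end{equation}

\section{Almost critical points and improved inequality}\label{s3}

This section proves the two analytic facts on which the min-max scheme rests. Let $\mathcal G$ be the set of $\beta\in(1,\infty)^S$ for which
\begin{equation}\label{trunc}
\Delta u=A\nabla V(u)+4\pi\mathcal P
\end{equation}
has a solution with $u-u^0+2\beta\ell\in E$. By weak compactness of balls in $E$, the set $\mathcal G$ is a countable union of closed sets.

\begin{pro}\label{p1}
For $b$ large the following hold.
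\begin{enumerate}
\item[a)] If $I_{b,\xi}$ has a critical point, then $\beta=b\xi/2\in\mathcal G$, and \eqref{cs} has a solution as in Theorem \ref{main}. The latter is true whenever $b\xi/2\in\mathcal G$.
\item[b)] Given $b$ and $\xi$, there are $a\in(1,2)$ and $\Gamma,\delta,c_b>0$ such that the function
$$F(\theta,v)=\theta^{-a}I_{b,\theta\xi}(v)+\Gamma(\theta-1),\qquad \theta\in[\tfrac12,2],$$
satisfies $\partial_\theta F\ge1+c_b\|v\|$ wherever $\|\partial_vF\|\le\delta$.
\end{enumerate}
\end{pro}

For the second statement fix $\xi^0\in\mathcal C$. From now on $\J$, $R^*$, $z^*$ and $\J^*$ refer to $\xi^0$. Put $\kappa=\min_{i\in S}\xi_i^0/(2R_i^*+2)$ and
$$M_i(z)=\max_{R_i^*\le r\le R_i^*+1}\big(\bar z_i(r)-\xi^0_i\ell(r)+\kappa(r-R_i^*)\big),\qquad i\in S.$$
Enumerate as $\mathcal A_1,\mathcal A_2,\dots$ the annuli centered at $0$ with positive rational radii. With $\vartheta$ the polar angle, define
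$$\Xi_m(z)=\Big((M_i(z))_{i\in S},\ \Big(\int_{\mathcal A_j}z\,e^{\sqrt{-1}\,k\vartheta}\,dy\Big)_{1\le j,k\le m}\Big)\in\R^S\times\C^{nm^2}.$$
This map is equivariant under rotations. They act trivially on $\R^S$ and with nonzero weights on $\C^{nm^2}$.

\begin{pro}\label{p2}
There is $\eta>0$ with the following property. Let $m_k,b_k\to\infty$ and $\xi_k\to\xi^0$. Let $v_k\in E$ have rescalings $z_k$ with $\|z_k-z^*\|_*\le\eta$ and $\Xi_{m_k}(z_k)=0$. Then
$$\liminf_k\,b_k^{-2}I_{b_k,\xi_k}(v_k)\ge\J^* ,$$
and the inequality is strict if $\|z_k-z^*\|_*=\eta$ for all $k$.
\end{pro}

\subsection{Proof of Proposition \ref{p1}}
We first bound the area of the region where $t$ is far from $\tau$.

\begin{lem}\label{area}
There is $\delta_0>0$, independent of $b$, such that $\|I_{b,\xi}'(v)\|\le\delta_0$ implies
$$\int\omega\le Cb^2,\qquad \|v_T\|_2\le Cb\,(1+\|\nabla v_T\|_2).$$
\end{lem}

\begin{proof}
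Let $\psi$ be smooth, convex and increasing, with $\psi(s)=e^s$ for $s\le\log\Lambda_1$, and affine for large $s$. The function $\Phi(u)=\psi(\log|t|_1)$ is convex. Its gradient is bounded and equals $t$ when $|t|_1\le\Lambda_1$, and $|\partial_i\partial_j\Phi|\le C\min\{1,t_i\}$. Set
$$\varphi=A\nabla\Phi(u)-\one,\qquad \mathcal E=\int\nabla^2\Phi(u)[\nabla u,\nabla u]+\chi'(W)\,Y(t).$$
The bound on the Hessian cancels the singularities of $\nabla u^{b,\xi}$, so $\mathcal E<\infty$. Also $\varphi$ is bounded, $\|\nabla\varphi\|_2^2\le C\mathcal E$, and $|\varphi_T|^2\le C\omega$ because $(A\tau)_T=\one$. Thus $\varphi\in E$. Since $\nabla V\cdot\varphi=\chi'(W)Y$,
\begin{equation}\label{bog}
I'(v)[\varphi]=\mathcal E-\int\nabla u^{b,\xi}\cdot\nabla\big(\nabla\Phi(u)\big)+\int g_v\cdot\varphi=\mathcal E+O(b).
\end{equation}
For the middle term we integrated by parts on a large disc with small discs around the vortex points removed. The integral of $|\nabla u^{b,\xi}|$ over the boundary circles is $O(b)$.

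Let $\zeta=\min\{(|t-\tau|-\e_0)^+,\e_0\}$. We have $\zeta\le C\omega$, so $\zeta\in L^1$. Where $\nabla\zeta\ne0$, \eqref{near} gives $Y\ge c$, and hence $|\nabla\zeta|\le C(\sum t_i|\nabla u_i|^2+Y)$. By the Sobolev inequality, $\|\zeta\|_2\le C\|\nabla\zeta\|_1\le C\mathcal E$. So the set $\{|t-\tau|>2\e_0\}$ has measure at most $C\mathcal E^2$. On its complement $\omega\le CY$. Therefore
$$\int\omega\le C(\mathcal E+\mathcal E^2),\qquad \|\varphi\|\le C(1+\mathcal E).$$
Now \eqref{bog} gives $\mathcal E\le Cb+C\delta_0(1+\mathcal E)$. For small $\delta_0$ we get $\mathcal E\le Cb$, and the first estimate follows.

Outside a set of measure $Cb^2$ we have $|v_T|\le C_1\sqrt\omega\le C_1$. Hence $\min\{|v_T|,C_1\}$ has $L^2$ norm at most $Cb$. By the Poincar\'e inequality for functions supported in a set of measure $Cb^2$, the function $(|v_T|-C_1)^+$ has $L^2$ norm at most $Cb\|\nabla v_T\|_2$.
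\end{proof}

\begin{proof}[Proof of a)]
Let $v$ be a critical point, so that $\Delta v=A(\nabla V+g_v)$. We claim that $|\nabla v|\le Cb$ on $B_{R_0}$.

The function $w=(A^{-1}v)_S$ satisfies $\|\Delta w\|_\infty\le C$ and $\|\Delta w\|_1\le Cb^2$, by \eqref{V} and Lemma \ref{area}. As $\nabla w\in L^2$, it is the Newtonian field of $\Delta w$. Thus $|\nabla w|\le C(\|\Delta w\|_\infty\|\Delta w\|_1)^{1/2}\le Cb$.

Next test the equation with $A\phi$, where $\phi_S=0$ and $\phi_T=A_{TT}^{-1}v_T$. This gives
$$\|\nabla v_T\|_2^2\le C\|\nabla V+g_v\|_2\,\|v_T\|_2\le Cb^2(1+\|\nabla v_T\|_2),$$
so $\|\nabla v_T\|_2\le Cb^2$. The interior gradient estimate on $B_b$ yields
$$|\nabla v_T|\le C\big(b\|\Delta v\|_\infty+b^{-1}\|\nabla v_T\|_2\big)\le Cb\quad\hbox{on }B_{b/2}.$$
Since $v$ is a linear function of $(w,v_T)$, the claim follows.

As $\int g^\perp=0$, we get $|L(v)|\le Cb\le b^{3/2}$. Hence $g_v=g^0+g^1$, the function $u$ solves \eqref{trunc}, and $\beta\in\mathcal G$.

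Now let $u$ be any solution of \eqref{trunc} with $v=u-u^{b,\xi}\in E$. Since $\Delta v$ is bounded and $\nabla v\in L^2$, the gradient $\nabla v$ is bounded. Together with $\omega\in L^1$, this gives $t\to\tau$ at infinity. The functions $t_i$ are smooth, and away from the vortex points
$$\Delta|t|_1=\sum_it_i|\nabla u_i|^2+\chi'(W)\Big(\sum_it_i(At)_i^2-At\cdot t\Big).$$
By the Cauchy--Schwarz inequality, $\sum t_i(At)_i^2\ge(At\cdot t)^2/|t|_1$. So $|t|_1$ is subharmonic on the bounded open set $\{|t|_1>\Lambda_0\}$, which must then be empty. Thus $\nabla V=-f$, and $u$ solves \eqref{cs}.

Near infinity, $|\Delta w|\le C\sum_{i\in S}|x|^{-2\beta_i}e^{v_i}$. After an inversion, $w$ is an $H^1$ function near the origin whose Laplacian is in $L^q$ for some $q>1$. So $w$ has a limit at infinity. Since $v_T\to0$, so does $v_S$.

Testing the equation with constant vectors in $\R^S$ gives the fluxes. Finally, test it with $\varphi=At-\one$, as in \eqref{bog}. The boundary terms now vanish, and the two terms containing $A(g^0+g^1)\cdot t$ cancel. We obtain $\mathcal E=\one\cdot(m^0+m^1)$.
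\end{proof}

\begin{proof}[Proof of b)]
Write $I=I_{b,\theta\xi}$, and suppose $\|I'(v)\|\le\delta_1$, with $\delta_1\le\delta_0$ to be chosen. Put $\mathsf d=\int Q(\nabla v)$ and $\mathsf c=\bar v_S(1)$. The quantities $g^1,m^1$ now refer to $\theta\xi$.

By Lemma \ref{area}, there is a disc depending only on $b$ such that $|t-\tau|\le2\e_0$ and $|x|\ge R_0$ on half of it. There $v_S\le C_b$ and $|v_T|\le C$. By the Poincar\'e inequality and Lemma \ref{area},
\begin{equation}\label{c}
|\mathsf c^+|+|\bar v_T(1)|+\|v_T\|_2\le C_b(1+\sqrt{\mathsf d}).
\end{equation}
Using \eqref{V}, we deduce that
$$I(v)\le\tfrac12\mathsf d+(m^0+m^1)_S\cdot\mathsf c+C_b(1+\sqrt{\mathsf d}).$$

A direct computation gives
$$\theta\partial_\theta I+I'(v)[v]=\mathsf d+\int\nabla V(u)\cdot(u-u^0)+\int(g_v+g^1)\cdot v .$$
The first integral is at least $-C_b$. Indeed, on $B_{R_0}$ and on $\{|t-\tau|>2\e_0\}$ we use \eqref{V}, $u^0\in L^1_{loc}$ and Lemma \ref{area}. On the remaining set, \eqref{near} shows that the terms with $i\in S$ are nonnegative and those with $i\in T$ are $O(\omega)$. Therefore
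$$\theta\partial_\theta I-aI+I'(v)[v]\ge\Big(1-\frac a2\Big)\mathsf d-\big((a-1)m^0-(2-a)m^1\big)_S\cdot\mathsf c-C_b(1+\sqrt{\mathsf d}).$$
Choose $a<2$ so close to $2$ that the vector in brackets has positive entries for all $\theta\in[\frac12,2]$. By \eqref{c}, the right-hand side is at least $c_b(\mathsf d+|\mathsf c|)-C_b$. It is therefore also at least $c_b\|v\|-C_b$, with new constants. For $\delta_1$ small the term $I'(v)[v]$ can be absorbed. Since $\partial_\theta F=\theta^{-a-1}(\theta\partial_\theta I-aI)+\Gamma$, it remains to take $\Gamma$ large and $\delta=\delta_1/4$.
\end{proof}

\subsection{Proof of Proposition \ref{p2}}
The main step is the following inequality for radial functions.

\begin{lem}\label{rad}
If $\eta$ is small, every radial $z\neq z^*$ with $\|z-z^*\|_*\le\eta$ and $M_i(z)=0$ for all $i\in S$ satisfies $\J(z)>\J^*$.
\end{lem}

\begin{proof}
Let $w=z-z^*$ and $U=U^*+w$. For $i\in S$ we have $U_i<0$ on $(R_i^*,R_i^*+1]$, because $M_i=0$. The same holds for $r\ge R_i^*+1$, by \eqref{UR} and \eqref{mean}, if $\eta$ is small. So $J(r)\supset J^*(r)$ almost everywhere.

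Put $\sigma(r)=t^*(r)-\tau^{J(r)}$. By \eqref{W},
$$W(\tau^{J})-W(t^*)=\tfrac12Q(A\sigma).$$
If $\tau^{J(r)}_i\ne0$, then $w_i(r)=0$. Hence $\dot w\cdot t^*=\dot w\cdot\sigma$ almost everywhere.

Fix a smooth cutoff $0\le\phi\le1$, supported in $[r_0,r_1]\subset(0,\infty)$ and equal to $1$ near all the intervals $[R_i^*,R_i^*+1]$, $i\in S$. Then $-\int rw\cdot dt^*=\int(r\phi w)^{\textstyle\cdot}\cdot t^*\,dr$. Setting $p=\dot w+A\sigma$, we obtain from \eqref{expand}
\begin{equation}\label{calib}
\frac{\J(z)-\J^*}{2\pi}=\frac\Pi2+\int_{r_0}^{r_1}(r\phi)^{\textstyle\cdot}\,w\cdot t^*\,dr,
\end{equation}
where
$$\Pi=\int_0^\infty\Big[\phi\,Q(p)+(1-\phi)\big(Q(\dot w)+Q(A\sigma)\big)\Big]r\,dr .$$
We may assume $\Pi<\infty$. Note that $\int_{r_0}^{r_1}|p|^2\le C\Pi$, and $|w|\le C\eta$ on $[r_0,r_1]$. Let
$$H_i=\{r\in[r_0,r_1]:\ r<R_i^*,\ w_i(r)\ne0\},\qquad i=1,\dots,n.$$
The last term of \eqref{calib} is bounded by $C\eta\sum|H_i|$. We claim that $|H_i|\le C\Pi$.

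On $H_i$ we have $i\in J\setminus J^*$, so $(A\sigma)_i=(\pi_J\one)_i\ge1$ by \eqref{proj}. This has two consequences. First, $\int_{H_i}(1-\phi)\le C\Pi$. Second, $1\le p_i-\dot w_i$ on $H_i$.

Let $a_i=-w_i(R_i^*)\ge0$ for $i\in S$, and $a_i=0$ for $i\in T$. On $[r_0,r_1]\cap\{r<R_i^*\}$ the derivative $\dot w_i$ vanishes almost everywhere outside $H_i$. Integrating by parts,
$$\int_{H_i}\phi\le\int_{H_i}|p_i|-\int_0^{R_i^*}\phi\,\dot w_i\le\frac14|H_i|+C\Pi+a_i+C\eta|H_i| .$$
For small $\eta$ this yields
\begin{equation}\label{H}
|H_i|\le C\Pi+2a_i .
\end{equation}

For $i\in S$, let $s_i$ be a point where the maximum defining $M_i$ is attained. Then $U_i(s_i)=-\kappa(s_i-R_i^*)$, while $U_i^*(s_i)\le-2\kappa(s_i-R_i^*)$ by \eqref{UR}. So $w_i(s_i)\ge\kappa(s_i-R_i^*)$. On $(R_i^*,s_i)$ the bounded function $\sigma$ vanishes almost everywhere outside the sets $H_j$ with $R_j^*>R_i^*$. Using $|p_i|\le\kappa+C|p_i|^2$, we get
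$$a_i+\kappa(s_i-R_i^*)\le\int_{R_i^*}^{s_i}\dot w_i\le\kappa(s_i-R_i^*)+C\Pi+C\sum_{j:\,R_j^*>R_i^*}|H_j| .$$
Together with \eqref{H}, this proves the claim by induction in decreasing order of $R_i^*$.

For small $\eta$, the right-hand side of \eqref{calib} is now at least $\Pi/4$. If $\Pi=0$, then all the $H_i$ are null sets, so $\sigma=0$ and $\dot w=0$. Since $w_i=0$ on $(r_0,\min\{R_i^*,r_1\})$, it follows that $w=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Pass to a subsequence that realizes the lower limit and along which $z_k\to z$ weakly for $\|\cdot\|_*$ and almost everywhere. The circular means converge locally uniformly in $(0,\infty)$. All the nonzero Fourier modes of $z$ vanish. So $z$ is radial, $M_i(z)=0$ for all $i\in S$, and $\|z-z^*\|_*\le\eta$.

We first show that the negative part of $V-V_\infty$ does not escape to infinity. Let $s=\frac14\min_{i\in S}\xi^0_i$. Consider the annulus $e^j<|y|<e^{j+1}$, and let $\tilde w$ be $z_k-z^*$ minus its mean there. By \eqref{UR} and \eqref{mean}, for $j$ and $k$ large,
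$$(z_k-\xi_k\ell)_i\le-2sj+\tilde w_i\qquad(i\in S)$$
on this annulus. By Trudinger's inequality, the set where $\tilde w_i>sj$ has measure at most $Ce^{2j-cj^2}$. On the rest of the annulus, $t_i\le e^{-sb_kj}$. By \eqref{V}, the integral of $(V-V_\infty)^-$ over $|y|>\varrho$ therefore tends to $0$ as $\varrho\to\infty$, uniformly for large $k$.

Next fix $y\neq 0$ with $z_k(y)\to z(y)$, and let $U=z-\xi^0\ell$. If $U_i(y)>0$ for some $i$, then $V\ge w_0\ge W(\tau^{J(y)})$ for large $k$. Otherwise $t_i\to0$ for all $i\in J(y)$, and $\liminf V\ge W(\tau^{J(y)})$ because $V\ge\min\{W,w_0\}$.

Apply Fatou's lemma on $B_\varrho$ and let $\varrho\to\infty$. By \eqref{scal},
$$\lim_kb_k^{-2}I_{b_k,\xi_k}(v_k)\ge\J(z)+\tfrac12\liminf_k\int Q(\nabla z_k-\nabla z).$$
If $z\ne z^*$, Lemma \ref{rad} gives the strict inequality. If $z=z^*$, the right-hand side equals $\J^*+\frac12\liminf\|z_k-z^*\|_*^2$, and the conclusion follows again.
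\end{proof}

\section{Min-max scheme}\label{s4}

We keep $\xi^0$ fixed and begin with the test functions. Unless stated otherwise, $z^R$ is built with $\xi^0$.

\begin{lem}\label{test}
Let $D=\{R\in\R^S:|R_i-R_i^*|\le d\}$, with $d$ small. Then:
\begin{enumerate}
\item[a)] $\|z^R-z^*\|_*<\eta$ on $D$, and $\pm M_i(z^R)>0$ on the face $R_i=R_i^*\pm d$;
\item[b)] $\J(z^R)$ is continuous on $D$, and $\J(z^R)<\J^*$ for $R\ne R^*$;
\item[c)] there are radial functions $v^R_{b,\xi}\in E$, continuous in $R\in D$, with the following property. As $b\to\infty$ and $\xi\to\xi^0$, their rescalings converge to $z^R$ in $\|\cdot\|_*$ and $b^{-2}I_{b,\xi}(v^R_{b,\xi})\to\J(z^R)$, uniformly on $D$.
\end{enumerate}
\end{lem}

\begin{proof}
Part a) follows from the continuity of $R\mapsto z^R$, from \eqref{UR} and from the choice of $\kappa$.

For b), fix $\varrho$ larger than $1$ and than all the radii. Integration by parts shows that, up to a constant independent of $R$,
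$$\frac1{2\pi}\mathcal D_{\xi^0}(z^R)=\int_0^\varrho\frac r2Q(\dot U^R)\,dr+A^{-1}\xi^0\cdot U^R(\varrho).$$
Hence, up to a constant,
$$\frac1{2\pi}\J(z^R)=\int_0^\varrho G_r(J_R(r))\,dr,\qquad G_r(J)=\frac r2Q(\pi_J\one)-\frac1{2r}Q(\pi_J\xi^0).$$
Let $s$ be a point where $J^*$ jumps, say from $J_-$ to $J_+$. For $d$ small and $|r-s|\le d$ we have $J_-\subset J_R(r)\subset J_+$. Away from these intervals, $J_R=J^*$.

By \eqref{key} and the continuity of $\Sigma$, we have $\pi_{J_+}(\xi^0-s\one)=\pi_{J_-}(\xi^0-s\one)$. Applying $\pi_J$, with $J_-\subset J\subset J_+$, gives $(\pi_J-\pi_{J_-})\xi^0=s(\pi_J-\pi_{J_-})\one$. Therefore
$$G_r(J)-G_r(J_-)=\frac12\Big(r-\frac{s^2}r\Big)\big(Q(\pi_J\one)-Q(\pi_{J_-}\one)\big).$$
Since $Q(\pi_J\one)$ is strictly increasing in $J$, the unique maximizer is $J_-$ for $r<s$ and $J_+$ for $r>s$. This proves b).

For c), let $z^R_\xi$ be built with $\xi$ in place of $\xi^0$. Let $u_i^0(\infty)$ denote the value of $u^0_i$ outside $B_{R_0}$. Consider the step function whose $i$-th component is $\log\tau_i^{J_R(r)}-u^0_i(\infty)$ for $r<R_i$, and $0$ for $r>R_i$. It vanishes for large $r$. Let $\zeta^R$ be its mollification in $r$ at scale $b^{-1/2}$, and put
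$$v^R_{b,\xi}(x)=b\,z^R_\xi(x/b)+\zeta^R(|x|/b).$$
Then $\|\zeta^R/b\|_*\to0$ and $\|z^R_\xi-z^R\|_*\to0$. By \eqref{UR}, $t(by)\to\tau^{J_R(|y|)}$ uniformly away from the origin and the circles $|y|=R_i$. For large $|y|$ we have $t_T=\tau_T$ and $t_i\le(|y|/R_i)^{-b\xi_i}$ for $i\in S$. Since $V$ is bounded, \eqref{V} and \eqref{scal} give the claim.
\end{proof}

The next lemma is our form of the monotonicity trick. Fix $b$ large and $\xi$, let $F$ be as in Proposition \ref{p1}, and put
$$\mathcal N=\{\theta\in(\tfrac12,1):\ \theta b\xi/2\notin\mathcal G\}.$$
We write $B^k$ for the closed unit ball of $\R^k$.

\begin{lem}\label{fill}
Let $\frac12<\theta''<\theta'\le1$, and suppose that $\mathcal N\cap(\theta'',\theta')$ has positive measure. Let $k\ge1$. Then every continuous map $\partial B^k\to[\theta',1]\times E$ on which $F\le\lambda$ extends to a map $B^k\to[\theta'',1]\times E$ on which $F\le\lambda+1$.
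\end{lem}

\begin{proof}
For $s\in(\theta'',\theta')$, let $\mu(s)$ be the infimum of $\max F$ over all extensions with values in $[s,1]\times E$. Suppose the statement is false. Then $\mu$ is finite, nondecreasing and at least $\lambda+1$. Choose $s\in\mathcal N$ at which $\mu$ is differentiable, and put $P=\mu'(s)+1$.

By Proposition \ref{p1} b), the points where $\|\partial_vF\|\le\delta$ and $\partial_\theta F\le4P$ form a bounded set. By Proposition \ref{p1} a), $F(s,\cdot)$ has no critical point. So \eqref{weak} gives $s_0>0$ and $\delta'\in(0,\delta)$ such that $\|\partial_vF\|>\delta'$ at all those points with $|\theta-s|\le2s_0$.

At each point we now choose a vector $X=(X_\theta,X_v)$ with $dF[X]<-1$.
\begin{itemize}
\item If $\|\partial_vF\|>\delta'$, take $X_\theta=0$ and a descent direction $X_v$ of norm $2/\delta'$.
\item Otherwise take $X_v=0$ and $X_\theta=-2/\partial_\theta F\in[-2,0)$. If $|\theta-s|\le2s_0$, then $\partial_\theta F>4P$, so $|X_\theta|<1/(2P)$.
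\end{itemize}
A partition of unity gives a bounded, locally Lipschitz vector field with $dF[X]\le-1$ and $X_\theta\le0$, and with $|X_\theta|\le1/(2P)$ for $|\theta-s|\le s_0$. Multiply it by a cutoff function of $F$ that vanishes for $F\le\lambda$ and equals $1$ for $F\ge\lambda+\frac12$.

For small $\epsilon>0$, take an extension with values in $[s,1]\times E$ and $\max F\le\mu(s)+\epsilon$. Let it flow for time $3\epsilon$. The boundary does not move. The new extension has $\max F\le\mu(s)-2\epsilon$ and $\theta\ge s-3\epsilon/(2P)$. Hence
$$\mu\big(s-3\epsilon/(2P)\big)\le\mu(s)-2\epsilon .$$
Letting $\epsilon\to0$ gives $\mu'(s)\ge4P/3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\xi^0\in\mathcal C$. We will find an open neighborhood $\mathcal W$ of $\xi^0$ and a number $b_0$ such that, for each $\xi\in\mathcal W$, we have $b\xi/2\in\mathcal G$ for almost every $b\ge b_0$. The set $\{|\xi|=1,\ \xi_i\ge\e\ (i\in S)\}$ is compact and $\mathcal G$ is measurable. So Fubini's theorem and Proposition \ref{p1} a) will then finish the proof.

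\smallskip
\emph{Step 1: choice of the constants.} Let $Z$ be the set of $v\in E$ whose rescaling satisfies $\|z-z^*\|_*\le\eta$ and $\Xi_m(z)=0$. Let $\partial Z$ be the part of $Z$ where $\|z-z^*\|_*=\eta$. By Proposition \ref{p2} and Lemma \ref{test}, we can fix $\alpha>0$, and then $m$, $\mathcal W$ and $b_0$, so that for $b\ge b_0$ and $\xi\in\mathcal W$
\begin{align}
b^{-2}I_{b,\xi}&\ge\J^*-\alpha\ \hbox{ on } Z,& b^{-2}I_{b,\xi}&\ge\J^*+4\alpha\ \hbox{ on }\partial Z,\label{low}\\
b^{-2}I_{b,\xi}(v^R_{b,\xi})&\le\J^*+\alpha\ \hbox{ on } D,& b^{-2}I_{b,\xi}(v^R_{b,\xi})&\le\J^*-4\alpha\ \hbox{ on }\partial D .\label{up}
\end{align}
We also require that the rescalings of $v^R_{b,\xi}$ satisfy Lemma \ref{test} a).

Let $B$ be the closed unit ball of $\C^q$, $q=nm^2+1$, with the scalar action of $S^1$. The action is free off the origin. So $D\times B$ is obtained from $D\times\{0\}$ by attaching finitely many free cells $S^1\times B^k$. We order them so that the first ones build $\partial(D\times B)$ from $\partial D\times\{0\}$. Their number $\nu$ depends only on $|S|$ and $q$. Enlarge $b_0$ so that
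\begin{equation}\label{loss}
\nu\,(1+4Cb^{3/2})\le\alpha b^2\qquad\hbox{for } b\ge b_0,
\end{equation}
where $C$ is the constant in \eqref{rot}.

\smallskip
\emph{Step 2: an equivariant map.} Suppose that, for some $\xi\in\mathcal W$, the set of $b\ge b_0$ with $b\xi/2\notin\mathcal G$ has positive measure. Fix a density point $b$ of this set, and consider the corresponding $F$ and $\mathcal N$. We can choose $1=\theta_0>\theta_1>\dots>\theta_\nu$, with $\theta_\nu$ as close to $1$ as we wish, so that $\mathcal N$ has positive measure in each $(\theta_j,\theta_{j-1})$. By \eqref{low} we may assume that, for $\theta\in[\theta_\nu,1]$,
\begin{equation}\label{lowF}
b^{-2}F>\J^*-2\alpha\ \hbox{ on }Z,\qquad b^{-2}F>\J^*+3\alpha\ \hbox{ on }\partial Z .
\end{equation}

Define $\gamma(R,0)=(1,v^R_{b,\xi})$. We extend $\gamma$ equivariantly over the cells, one at a time, with $S^1$ acting trivially on $\theta$. For the $j$-th cell, Lemma \ref{fill} extends $\gamma$ from $\{1\}\times\partial B^k$ to $\{1\}\times B^k$, with values in $[\theta_j,1]\times E$. If $k=0$, we use instead any point of $\gamma(\partial D\times\{0\})$. We then extend to $S^1\times B^k$ by rotation.

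By \eqref{rot}, each step raises the maximum of $F$ by at most $1+4Cb^{3/2}$. By \eqref{up} and \eqref{loss}, the resulting map $\gamma:D\times B\to[\theta_\nu,1]\times E$ satisfies
\begin{equation}\label{upF}
b^{-2}F\circ\gamma\le\J^*+2\alpha\ \hbox{ on }D\times B,\qquad b^{-2}F\circ\gamma\le\J^*-3\alpha\ \hbox{ on }\partial(D\times B).
\end{equation}

\smallskip
\emph{Step 3: conclusion.} For a point of $D\times B$, let $z$ be the rescaling of the $E$-component of $\gamma$. The set $\mathcal O=\{\|z-z^*\|_*<\eta\}$ is invariant and relatively open in $D\times B$, and it contains $D\times\{0\}$. The map $\Xi=\Xi_m(z):\mathcal O\to\R^S\times\C^{q-1}$ is equivariant.

By \eqref{lowF} and \eqref{upF}, $\gamma$ avoids $\partial Z$, and its restriction to $\partial(D\times B)$ avoids $Z$. So the zero set of $\Xi$ is compact and disjoint from $\partial(D\times B)$. On $D\times\{0\}$, the first component of $\Xi$ has degree $1$, by the sign conditions in Lemma \ref{test} a). This contradicts Lemma \ref{bu} below.
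\end{proof}

\section{Appendix: a Borsuk--Ulam type lemma}

The following is a local form of a known result (see \cite{fhr}). We include the short proof.

\begin{lem}\label{bu}
Let $D\subset\R^d$ be a closed cube with the trivial action of $S^1$, and let $B\subset\C^q$ be the closed unit ball with the scalar action. Let $S^1$ act on $\C^{q-1}$ with nonzero weights $k_1,\dots,k_{q-1}$. Let $\mathcal O\supset D\times\{0\}$ be an invariant, relatively open subset of $D\times B$. Suppose that
$$\Xi=(\Xi',\Xi''):\mathcal O\to\R^d\times\C^{q-1}$$
is continuous and equivariant, and that its zero set $\mathcal K$ is compact and disjoint from $\partial(D\times B)$. Then $\deg(\Xi'(\cdot,0),D,0)=0$.
\end{lem}

\begin{proof}
We use Borel cohomology with rational coefficients, so that $H^*_{S^1}({\rm pt})=\mathbb Q[x]$ with $x$ of degree $2$. Pull back by $\Xi$ the Thom class of $\R^d\times\C^{q-1}$. By excision we obtain a class in
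$$H^{d+2q-2}_{S^1}(\mathcal O,\mathcal O\setminus\mathcal K)\cong H^{d+2q-2}_{S^1}\big(D\times B,(D\times B)\setminus\mathcal K\big).$$
Let $\varkappa$ be its restriction to the pair $(D\times B,\partial(D\times B))$. By the Thom isomorphism, this pair has no equivariant cohomology in degrees below $d+2q$. So $\varkappa=0$.

On the other hand, $\Xi''=0$ on $D\times\{0\}$ by equivariance. Hence the restriction of $\varkappa$ to $(D,\partial D)\times\{0\}$ is the generator of $H^d(D,\partial D)$ multiplied by
$$\pm\deg(\Xi'(\cdot,0),D,0)\;k_1\cdots k_{q-1}\,x^{q-1}.$$
The degree must therefore vanish.
\end{proof}

\end{document}
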